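\documentclass[10pt]{article}
\usepackage{amsmath, amsthm, amsfonts, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\e{\varepsilon}
\def\ii{{\rm i}}
\def\ee{{\rm e}}
\def\R{{\mathbb R}}
\def\En{{\mathcal E}}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}

\title{\sc High-contrast composites above the homogenisation range: absorption, opacity, and a Kronig-Penney model for inclusions of constant width}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the double-porosity operator in $\R^d,$ $d\ge2,$ with microstructure size $\e,$ at frequencies $1\ll k\lesssim\e^{-1}.$ This range extends from the end of the two-scale theory to the Bragg scale. We prove norm-resolvent asymptotics that are uniform over the whole range and require no periodicity. For real-analytic, positively curved soft inclusions there are exactly two effective models. Inclusions of constant width lead to a Kronig-Penney model. Every other shape leads to an absorbing boundary condition, although the composite is lossless. In the second case the composite is opaque for all times: wave energy travels at most a bounded distance, up to a drift whose speed vanishes as the frequency grows. In the first case periodic composites transmit energy ballistically. Opacity is proved for every smooth inclusion with connected boundary in which a positive-measure set of normal billiard rays never returns normally.
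\end{abstract}

\section{Introduction}

A composite whose components have comparable stiffness behaves, at wavelengths much larger than its microstructure, like a homogeneous medium, and this holds in the operator-norm sense \cite{BS}. The picture changes for the ``double-porosity'' problem
\begin{equation}
-{\rm div}\bigl(a^\e(x/\e)\nabla u\bigr)-k^2u=f,\qquad f\in L^2(\R^d),
\label{orig}
\end{equation}
where $a^\e=1$ in a stiff matrix and $a^\e=\e^2$ in soft inclusions. The inclusions resonate at frequencies $k$ of order one, so that the effective medium is dispersive and has band gaps \cite{HL, Zh1, Zh2}. For $k$ in a bounded set, norm-resolvent asymptotics for (\ref{orig}) are now well understood \cite{CC, CEK, CKS}.

In one dimension, Cherednichenko and Kiselev \cite{CK} showed that the limit is a Kronig-Penney model. If the soft and stiff layers have lengths $l$ and $1-l,$ its dispersion relation at quasimomentum $\tau$ is
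\begin{equation}
2\cot kl-2\cos\tau\csc kl=(1-l)k.
\label{KP1}
\end{equation}
They also singled out for further study the transitional and high-frequency regimes $k^2\sim\e^{-\alpha},$ $0<\alpha\le2.$ For $d\ge2$ these regimes pose a new difficulty. An inclusion has on average about $k^{d-1}$ resonances per unit interval of frequencies, and the effective coefficient of the two-scale theory involves all of them. Individually they are out of reach for all but a few shapes, so it is not evident that there is any effective law for large $k.$

We show that there is one, and that it is determined by the billiard rays that leave the boundary $\Gamma$ of an inclusion along the normal. We call a point of $\Gamma$ \emph{escaping} if its normal ray is always reflected transversally and never meets $\Gamma$ normally again. Our results hold uniformly for $1\ll k\le b/\e,$ where $b>0$ is arbitrary, and are as follows.

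\begin{enumerate}
\item If almost every point is escaping, then in the norm-resolvent sense the inclusions act on the matrix as an \emph{absorbing boundary} (Theorem \ref{thm:res}). In a periodic composite with $k\ll\e^{-1},$ the matrix obeys a damped wave equation whose damping constant is the area of $\Gamma$ divided by the volume of the matrix in a cell (Corollary \ref{cor:long}).

\item If the inclusions have constant width, the effective model is instead of Kronig-Penney type, with a dispersion relation of the form (\ref{KP1}).

\item If the escaping points have positive measure, the composite is \emph{opaque}. For every $\sigma>0,$ a wave of sufficiently high frequency moves its energy in time $t$ by a distance at most $C(1+\sigma|t|),$ with $C$ independent of $\sigma.$ This holds for \emph{all} $t,$ whereas the wave speed in the matrix equals one (Theorem \ref{thm:opaque}). By contrast, periodic arrays of inclusions of constant width transport energy at a speed bounded below (Theorem \ref{thm:transp}).
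\end{enumerate}

For real-analytic inclusions of positive curvature these cases are exhaustive. Such an inclusion either has constant width, or almost all of its boundary points are escaping. This gives our main result, Theorem \ref{thm:main}: \emph{a periodic array of such inclusions is opaque if and only if they do not have constant width.} The layer and the ball, which are the standard explicit examples of the theory, are thus exceptional at high frequencies. Every ellipsoid other than a ball produces an opaque composite.

Section \ref{sec:setup} introduces the $M$-function of an inclusion and the Kre\u\i n formula. Section \ref{sec:rays} treats the geometry of normal rays, and Section \ref{sec:M} derives the high-frequency asymptotics of the $M$-function. The resolvent estimates are proved in Section \ref{sec:res}, and the results on energy transport in Section \ref{sec:transport}. Section \ref{sec:earlier} discusses related work and the limitations of our results.

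Throughout, $k=s+\ii\sigma$ with $s\in\R$ and $0<\sigma\le1,$ and inner products are linear in the first argument. Constants $C,c>0$ depend only on $b$ and the geometric data of Section \ref{sec:op}, while $C_\sigma$ may also depend on $\sigma.$ We write $\eta(s)$ for any function that depends only on these data and on $\sigma$ and tends to zero as $s\to+\infty.$ None of these quantities depends on $\e.$

\section{The operator, the $M$-function, and the Kre\u\i n formula}
\label{sec:setup}

\subsection{The operator}
\label{sec:op}

Let $D\subset\R^d,$ $d\ge2,$ be a bounded domain whose boundary $\Gamma$ is $C^\infty$ and connected, with outward unit normal $\nu.$ The inclusions $D_j$ are congruent copies of $D.$ We assume that their mutual distances are at least $\delta_0>0$ and that every ball of radius $L$ contains one of them. Otherwise their positions and orientations are arbitrary. We call the arrangement \emph{periodic} if $\overline D\subset Y:=(0,1)^d$ and $D_j=D+j,$ $j\in{\mathbb Z}^d.$ Set
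\[
\Omega_0:=\bigcup_jD_j,\qquad \Omega:=\R^d\setminus\overline{\Omega_0}.
\]
After the unitary rescaling $x=\e y,$ $0<\e\le1,$ the operator in (\ref{orig}) becomes the self-adjoint operator $A=A_\e$ in $L^2(\R^d)$ defined by the form
\[
\int_{\R^d}a|\nabla u|^2dy,\quad u\in H^1(\R^d),\qquad a=\e^{-2}\ \text{in }\Omega,\quad a=1\ \text{in }\Omega_0.
\]
We identify each $\partial D_j$ with $\Gamma$ and write $\gamma_ju$ for the trace of $u$ on it. The norm in $H^{1/2}(\Gamma)$ is $\|g\|_{1/2}:=\|(1-\Delta_\Gamma)^{1/4}g\|,$ and $\|B\|_*$ is the norm of an operator $B:H^{1/2}(\Gamma)\to H^{-1/2}(\Gamma).$ Since the inclusions have disjoint collars,
\begin{equation}
\sum_j\|\gamma_ju\|_{1/2}^2\le C\|u\|^2_{H^1(\Omega)}.
\label{trace}
\end{equation}

\subsection{The $M$-function of an inclusion}

For $g\in H^{1/2}(\Gamma),$ let $w=\Pi(k)g$ be the solution of $(\Delta+k^2)w=0$ in $D$ with $w|_\Gamma=g.$ Define
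\[
\Lambda(k)g:=\partial_\nu w,\qquad M(k):=k^{-1}\Lambda(k).
\]
Thus $M$ is the usual Weyl-Titchmarsh function of $D,$ divided by $-k.$ Green's formula gives
\begin{gather}
\la M(k)g,g'\ra=\la M(k)\overline{g'},\overline g\ra,
\label{sym}\\
-\Im\la M(k)g,g\ra=\sigma\bigl(\|w\|^2+|k|^{-2}\|\nabla w\|^2\bigr)\ge0.
\label{diss}
\end{gather}

\begin{lemma}
\label{lem:apriori}
For all $s\in\R$ one has $\|\Pi(k)g\|_{L^2(D)}\le C_\sigma\|g\|$ and
\begin{gather}
\|\Lambda(k)g\|\le C_\sigma\bigl(|k|\|g\|+\|\nabla_\Gamma g\|\bigr),
\label{LamL2}\\
|\la M(k)g,g'\ra|\le C_\sigma\bigl(\|g\|+|k|^{-1/2}\|g\|_{1/2}\bigr)\bigl(\|g'\|+|k|^{-1/2}\|g'\|_{1/2}\bigr).
\label{Mbound}
\end{gather}
\end{lemma}

\begin{proof}
Let $v\in H^2(D)$ and $F=-(\Delta+k^2)v.$ Multiply this equation by $Z\cdot\nabla\overline v,$ where $Z$ is a smooth real vector field equal to $\nu$ on $\Gamma,$ and take real parts. Since $|\Im k^2|\le2|k|,$ this yields the Rellich inequality
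\begin{equation}
\|\partial_\nu v\|_\Gamma^2\le\|\nabla_\Gamma v\|_\Gamma^2+|k|^2\|v\|_\Gamma^2+C\bigl(\|\nabla v\|^2+|k|^2\|v\|^2+\|F\|^2\bigr).
\label{Rellich}
\end{equation}
If $v|_\Gamma=0,$ the imaginary part of $k^{-1}\la F,v\ra$ gives
\begin{equation}
|k|\|v\|+\|\nabla v\|\le2\sigma^{-1}\|F\|,
\label{Dir}
\end{equation}
and so $\|\partial_\nu v\|_\Gamma\le C_\sigma\|F\|.$ For the solution $v$ with $-\overline k$ in place of $k,$ we have $\la\Pi(k)g,F\ra=-\la g,\partial_\nu v\ra.$ This proves the bound for $\Pi(k).$

Next, apply (\ref{Rellich}) to $w=\Pi(k)g$ with $g$ smooth. Together with $\|\nabla w\|^2\le|k|^2\|w\|^2+\|\partial_\nu w\|_\Gamma\|g\|,$ this gives (\ref{LamL2}). In terms of $G:=(|k|^2-\Delta_\Gamma)^{1/2},$ we have shown that $\|\Lambda G^{-1}\|\le C_\sigma.$ By (\ref{sym}) the same bound holds for $G^{-1}\Lambda,$ and by interpolation for $G^{-1/2}\Lambda G^{-1/2}.$ This implies (\ref{Mbound}).
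\end{proof}

The estimate (\ref{Mbound}) allows us to pass from weak asymptotics to asymptotics in norm.

\begin{lemma}
\label{lem:upgrade}
Let the operators $B(s),$ $s\ge1,$ satisfy an estimate of the form (\ref{Mbound}) with some constant independent of $s.$ Suppose that for all $g,g'\in C^\infty(\Gamma)$
\[
\limsup_{s\to+\infty}|\la B(s)g,g'\ra|\le\delta\|g\|\|g'\|.
\]
Then $\limsup_{s\to+\infty}\|B(s)\|_*\le\delta.$
\end{lemma}

\begin{proof}
Let $Q_n$ be the spectral projection of $(1-\Delta_\Gamma)^{1/4}$ for the interval $[1,n].$ Its range is finite-dimensional, so $\limsup\|Q_nB(s)Q_n\|_*\le\delta.$ Since $\|(I-Q_n)g\|\le n^{-1}\|g\|_{1/2},$ the estimate (\ref{Mbound}) shows that the remaining part of $B(s)$ has norm $O(n^{-1}+s^{-1/2}).$ Let $s\to\infty$ and then $n\to\infty.$
\end{proof}

\subsection{Kre\u\i n resolvent formula}

For $B:H^{1/2}(\Gamma)\to H^{-1/2}(\Gamma),$ let $T_B(k):H^1(\Omega)\to H^1(\Omega)^*$ be the operator of the form
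\[
t_B(k)[u,v]:=\e^{-2}\la\nabla u,\nabla v\ra_\Omega-k^2\la u,v\ra_\Omega+k\sum_j\la B\gamma_ju,\gamma_jv\ra.
\]
If $\Im\la Bg,g\ra\le0$ for all $g,$ then
\begin{equation}
-\Im\bigl(k^{-1}t_B(k)[u,u]\bigr)\ge\sigma\bigl(\|u\|_\Omega^2+(\e|k|)^{-2}\|\nabla u\|_\Omega^2\bigr).
\label{coerc}
\end{equation}
By the Lax-Milgram lemma $T_B(k)$ is then invertible, and
\begin{equation}
\bigl\|T_B(k)^{-1}\bigr\|_{H^1(\Omega)^*\to H^1(\Omega)}\le C(\sigma|k|)^{-1}\qquad\text{for }\ |s|\le b/\e.
\label{Tinv}
\end{equation}

Let $S(k)u$ be the extension of $u\in H^1(\Omega)$ by $\Pi(k)\gamma_ju$ into each $D_j.$ By Lemma \ref{lem:apriori}, the operator $S(k):H^1(\Omega)\to L^2(\R^d)$ has norm at most $C_\sigma.$ Green's formula shows that for all $V\in H^1(\R^d)$
\begin{equation}
\la a\nabla S(k)u,\nabla V\ra-k^2\la S(k)u,V\ra=t_M(k)[u,V|_\Omega],
\label{lift}
\end{equation}
where $t_M(k)$ stands for $t_{M(k)}(k).$ Finally, let $R_0(k)$ be the resolvent at $k^2$ of the Dirichlet Laplacian on $\Omega_0,$ extended by zero to $L^2(\R^d).$

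\begin{proposition}
One has
\begin{equation}
(A-k^2)^{-1}=R_0(k)+S(k)\,T_M(k)^{-1}S(-\overline k)^*.
\label{Krein}
\end{equation}
\end{proposition}

\begin{proof}
If $u=(A-k^2)^{-1}f,$ then $u=R_0(k)f+S(k)(u|_\Omega).$ Test the equation for $u$ with $V=S(-\overline k)v,$ $v\in H^1(\Omega).$ The term $R_0(k)f$ does not contribute, because it vanishes on each $\partial D_j$ and $V$ solves the adjoint equation in $D_j.$ By (\ref{lift}), we obtain $t_M(k)[u|_\Omega,v]=\la f,S(-\overline k)v\ra.$
\end{proof}

\section{Normal rays}
\label{sec:rays}

\begin{definition}
The \emph{normal ray} of $y\in\Gamma$ is the unit-speed billiard trajectory in $D$ that leaves $y$ at time zero in the direction $-\nu(y).$ Let $E_T$ be the set of $y$ whose normal ray meets $\Gamma$ finitely many times in the time interval $(0,T],$ always transversally and never normally. The points of $E:=\bigcap_{T>0}E_T$ are called \emph{escaping}.
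\end{definition}

Transversal reflections depend continuously on the initial point, so each $E_T$ is open. We say that $D$ is \emph{positively curved} if it is convex and all principal curvatures of $\Gamma$ are positive. A convex domain has \emph{constant width} $\ell$ if any two parallel supporting hyperplanes are at distance $\ell.$ In each dimension there is an infinite-dimensional family of real-analytic, positively curved domains of constant width: add to the support function of a ball any small odd analytic function on the sphere.

\begin{proposition}
\label{prop:rigid}
Let $D$ be positively curved, with real-analytic boundary. If $D$ does not have constant width, then $|\Gamma\setminus E|=0.$
\end{proposition}

\begin{proof}
All reflections are transversal by convexity. They do not accumulate in finite time ({\it cf.} \cite{Halpern}). Indeed, successive angles $\alpha_n$ between a ray and $\Gamma$ satisfy $\alpha_{n+1}\ge\alpha_n-C\alpha_n^2,$ and the $n$th chord has length at least $c\alpha_n.$ Hence the sum of the chord lengths diverges.

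Let $y_n(y)$ be the $n$th reflection point of the normal ray of $y,$ let $\xi_n(y)$ be the tangential component of its velocity there, and let $L_n(y)$ be the total length of its first $n$ chords. These functions are real-analytic on the connected manifold $\Gamma,$ and $\Gamma\setminus E=\bigcup_{n\ge1}\{\xi_n=0\}.$ If this set has positive measure, then $\xi_n\equiv0$ for some $n.$

The first variation formula gives $dL_n=\xi_n\cdot dy_n=0,$ so $L_n$ is constant. Let $\ell$ be the diameter of $D.$ A chord of length $\ell$ is normal to $\Gamma$ at both ends, so $L_n=n\ell$ at its endpoints, and therefore everywhere. No chord is longer than $\ell.$ It follows that the first chord of every normal ray has length $\ell$ and is normal at both ends. Thus the width of $D$ in every direction $\nu(y)$ equals $\ell.$
\end{proof}

\begin{remark}
\label{rem:generic}
{\rm The property $|\Gamma\setminus E|=0$ is also Baire generic among $C^\infty$ positively curved domains. For fixed $n,m,$ the condition $|\{\xi_n=0\}|<1/m$ is open, by upper semicontinuity of the measure of a zero set. It is dense by Proposition \ref{prop:rigid}.}
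\end{remark}

\section{High-frequency asymptotics of the $M$-function}
\label{sec:M}

In this section $\sigma$ is fixed and $s\to+\infty.$

\subsection{Escaping rays}

We use the theorem of Melrose and Sj\"ostrand \cite{MS}, \cite[Theorem 24.5.3]{Hor} in the following form. The boundary wave front set of a solution of the wave equation with zero Dirichlet data is a union of maximally extended generalised bicharacteristics, and it contains the wave front set of the Neumann trace. A generalised bicharacteristic is an ordinary billiard trajectory, and is uniquely determined, for as long as it meets the boundary transversally.

\begin{lemma}
\label{lem:escape}
Let $T\ge3,$ $g\in C_0^\infty(E_T)$ and $g'\in C^\infty(\Gamma).$ Then
\[
\limsup_{s\to+\infty}\bigl|\la(M(k)+\ii)g,g'\ra\bigr|\le C_\sigma\ee^{-\sigma T/2}\|g\|\|g'\|,
\]
where $C_\sigma$ does not depend on $T.$
\end{lemma}

\begin{proof}
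Let $w$ solve the wave equation in $\R\times D,$ vanish for $t<0,$ and have the boundary value $\delta(t)g.$ Set $F(t):=\la\partial_\nu w(t),g'\ra.$ The Fourier-Laplace transform of $w$ is $\Pi(k)g,$ so that
\[
\widehat F(k):=\int\ee^{\ii kt}F(t)\,dt=\la\Lambda(k)g,g'\ra.
\]

For small $t$ the solution has the progressive wave expansion
\[
w\sim\sum_{n\ge0}a_n(y)H_n\bigl(t-{\rm dist}(y,\Gamma)\bigr).
\]
Here $H_0=\delta,$ and $H_n$ is its $n$-fold causal primitive. The amplitudes $a_n$ solve the transport equations along the normals, with $a_0|_\Gamma=g$ and $a_n|_\Gamma=0$ for $n\ge1.$ They are therefore supported on the normals issuing from ${\rm supp}\,g.$ It follows that near $t=0$
\begin{equation}
F=\la g,g'\ra\,\delta'+{\rm const}\cdot\delta+\text{a bounded function}.
\label{F0}
\end{equation}

The expansion also shows that for small $t>0$ the wave front set of $w$ lies on the normal rays from ${\rm supp}\,g.$ By the Melrose-Sj\"ostrand theorem this remains true for $0<t\le T.$ These rays do not meet $\Gamma$ normally, so the wave front set of $\partial_\nu w$ over $(0,T)\times\Gamma$ contains no covector with zero component along $\Gamma.$ Only such covectors survive integration over $\Gamma.$ Hence $F$ is smooth on $(0,T).$

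Fix a smooth function $\varrho$ with $\varrho(t)=1$ for $t\le-2$ and $\varrho(t)=0$ for $t\ge-1.$ By (\ref{F0}), the transform of $\varrho(t-T)F(t)$ equals $-\ii k\la g,g'\ra+O(1).$ The function $q(t):=\ee^{-\sigma t/2}(1-\varrho(t))$ is in the Schwartz class, and
\[
\ee^{-\sigma t}\bigl(1-\varrho(t-T)\bigr)F(t)=\ee^{-\sigma T/2}q(t-T)\cdot\ee^{-\sigma t/2}F(t).
\]
The transform of $(1-\varrho(t-T))F(t)$ at $k$ is therefore bounded by
\[
\frac{\ee^{-\sigma T/2}}{2\pi}\int_\R|\widehat q(r)|\,\bigl|\widehat F(s-r+\ii\sigma/2)\bigr|\,dr.
\]
Divide by $|k|$ and use (\ref{Mbound}) with $\sigma/2$ in place of $\sigma.$ By dominated convergence, the upper limit of the quotient is at most $C_\sigma\ee^{-\sigma T/2}\|g\|\|g'\|.$
\end{proof}

\begin{proposition}
\label{prop:escape}
1. If $|\Gamma\setminus E|=0,$ then $\|M(k)+\ii\|_*\le\eta(s).$

2. For any fixed compact set $E_0\subset E$ and all $g\in H^{1/2}(\Gamma),$
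\begin{equation}
-\Im\la M(k)g,g\ra\ge\|g\|^2_{L^2(E_0)}-\eta(s)\|g\|_{1/2}^2.
\label{absorb}
\end{equation}
\end{proposition}

\begin{proof}
1. Let $g,g'$ be smooth and $\chi\in C_0^\infty(E_T),$ $0\le\chi\le1.$ Apply Lemma \ref{lem:escape} to $\chi g$ and (\ref{Mbound}) to $(1-\chi)g.$ This gives
\[
\limsup_{s\to+\infty}|\la(M+\ii)g,g'\ra|\le C_\sigma\bigl(\ee^{-\sigma T/2}\|g\|+\|(1-\chi)g\|\bigr)\|g'\|.
\]
The open set $E_T$ has full measure, so the right-hand side can be made arbitrarily small by choosing first $T$ and then $\chi.$ The claim follows from Lemma \ref{lem:upgrade} with $\delta=0.$

2. Take $\chi$ as above with $\chi=1$ on $E_0,$ and set
\[
B:=(M+\ii)\chi+\chi(M+\ii)(1-\chi).
\]
Lemma \ref{lem:escape} applies to the first term directly, and to the second after using (\ref{sym}). By Lemma \ref{lem:upgrade}, $\limsup\|B\|_*\le C_\sigma\ee^{-\sigma T/2}.$ Moreover,
\[
\la Mg,g\ra=\la Bg,g\ra-\ii\int_\Gamma(2\chi-\chi^2)|g|^2+\bigl\la M(1-\chi)g,(1-\chi)g\bigr\ra.
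\]
The last term has non-positive imaginary part by (\ref{diss}). Since $T$ is arbitrary, (\ref{absorb}) follows.
\end{proof}

\subsection{Inclusions of constant width}

Let $D$ be positively curved and of constant width $\ell.$ Denote by $h$ its support function, extended homogeneously with degree one. For $\omega\in{\mathbb S}^{d-1},$ the point of $\Gamma$ with normal $\omega$ is $y(\omega)=\nabla h(\omega).$ The matrix $R(\omega):=\nabla^2h(\omega)|_{\omega^\perp}$ is positive definite, and the surface measure on $\Gamma$ is $\rho(\omega)d\omega,$ where $\rho:=\det R.$ Differentiating $h(\omega)+h(-\omega)=\ell|\omega|$ gives
\begin{equation}
y(\omega)-y(-\omega)=\ell\omega,\qquad R(\omega)+R(-\omega)=\ell I.
\label{cw}
\end{equation}
Define a self-adjoint unitary operator $W$ in $L^2(\Gamma)$ and a phase $\varphi$ by
\[
(Wg)\bigl(y(\omega)\bigr):=\sqrt{\frac{\rho(-\omega)}{\rho(\omega)}}\;g\bigl(y(-\omega)\bigr),\qquad \varphi:=k\ell-\frac{\pi(d-1)}2.
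\]
With $\zeta:=\ee^{\ii\varphi},$ set
\begin{equation}
M_{\rm KP}(k):=-\ii(I-\zeta W)(I+\zeta W)^{-1}=\cot\varphi-W\csc\varphi.
\label{MKP}
\end{equation}
The two expressions agree because $W^2=I.$ Since $|\zeta|=\ee^{-\sigma\ell}<1,$ we have $\|M_{\rm KP}(k)\|\le C_\sigma$ and $\Im\la M_{\rm KP}(k)g,g\ra\le0.$

\begin{proposition}
\label{prop:cw}
One has $\|M(k)-M_{\rm KP}(k)\|_*\le\eta(s).$
\end{proposition}

\begin{proof}
For $\beta\in C^\infty({\mathbb S}^{d-1})$ consider the exact solution of the Helmholtz equation
\[
w(y):=\Bigl(\frac s{2\pi}\Bigr)^{(d-1)/2}\int_{{\mathbb S}^{d-1}}\ee^{\ii k\Phi(y,\omega)}\beta(\omega)\,d\omega,\qquad\Phi(y,\omega):=y\cdot\omega-h(\omega).
\]
Let $y=y(\nu)\in\Gamma.$ A direction $\omega$ is critical for $\Phi(y,\cdot)$ if and only if $y$ lies on the normal line at $y(\omega).$ By (\ref{cw}) and convexity, this line meets $\Gamma$ only at $y(\pm\omega).$ So the critical points are $\omega=\nu$ and $\omega=-\nu,$ with critical values $0$ and $-\ell.$ The spherical Hessian of $\Phi$ is $-R(\omega)-\Phi I.$ It equals $-R(\nu)$ at the first point and, by (\ref{cw}), $R(\nu)$ at the second.

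We apply the stationary phase method, with $\ee^{-\sigma\Phi}$ included in the amplitude. The point $\omega=-\nu$ contributes
\[
p\bigl(y(\nu)\bigr):=\rho(\nu)^{-1/2}\,\ee^{\ii\pi(d-1)/4}\,\ee^{-\ii k\ell}\beta(-\nu),
\]
and the point $\omega=\nu$ contributes $\rho(\nu)^{-1/2}\ee^{-\ii\pi(d-1)/4}\beta(\nu)=\zeta(Wp)(y(\nu)).$ The normal derivative inserts the factor $\ii k\,\omega\cdot\nu.$ Hence, uniformly on $\Gamma$ and for $\beta$ in bounded subsets of $C^\infty,$
\[
w|_\Gamma=(I+\zeta W)p+O(s^{-1}),\qquad k^{-1}\partial_\nu w=-\ii(I-\zeta W)p+O(s^{-1}).
\]

Given a smooth $g,$ choose $\beta$ so that $p=(I+\zeta W)^{-1}g.$ This $\beta$ is bounded in $C^\infty$ uniformly in $s.$ For smooth $g',$ the relations (\ref{sym}) and (\ref{LamL2}) show that $\la M(w|_\Gamma-g),g'\ra=O(s^{-1}).$ Therefore $\la(M-M_{\rm KP})g,g'\ra=O(s^{-1}),$ and Lemma \ref{lem:upgrade} completes the proof.
\end{proof}

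\section{Behaviour of the resolvents}
\label{sec:res}

\begin{theorem}
\label{thm:res}
Suppose that one of the following holds:

{\rm (a)} $|\Gamma\setminus E|=0,$ and $M_0(k):=-\ii I;$

{\rm (b)} $D$ is positively curved and of constant width, and $M_0(k):=M_{\rm KP}(k).$

\noindent Then for all $\e\in(0,1]$ and $1\le s\le b/\e,$ in the operator norm of $L^2(\R^d),$
\begin{equation}
\bigl\|(A_\e-k^2)^{-1}-R_0(k)-S(k)\,T_{M_0}(k)^{-1}S(-\overline k)^*\bigr\|\le\frac{\eta(s)}s.
\label{mainres}
\end{equation}
In particular, if $P$ denotes restriction to the matrix, then
\begin{equation}
\bigl\|P(A_\e-k^2)^{-1}P^*-T_{M_0}(k)^{-1}\bigr\|_{L^2(\Omega)\to L^2(\Omega)}\le\frac{\eta(s)}s.
\label{stiffres}
\end{equation}
\end{theorem}

\begin{proof}
By (\ref{trace}) and Propositions \ref{prop:escape} and \ref{prop:cw}, the operator $T_M-T_{M_0}$ from $H^1(\Omega)$ to $H^1(\Omega)^*$ has norm at most $s\eta(s).$ The identity $T_M^{-1}-T_{M_0}^{-1}=T_M^{-1}(T_{M_0}-T_M)T_{M_0}^{-1}$ and (\ref{Tinv}) give $\|T_M^{-1}-T_{M_0}^{-1}\|\le\eta(s)/s.$ It remains to use (\ref{Krein}) and the bound for $S.$
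\end{proof}

In case (a), the function $u=T_{M_0}(k)^{-1}f$ solves
\begin{equation}
-\e^{-2}\Delta u-k^2u=f\ \ \text{in }\Omega,\qquad\e^{-2}\partial_\nu u=-\ii ku\ \ \text{on }\partial\Omega.
\label{imped}
\end{equation}
With the time dependence $\ee^{-\ii kt},$ this is the absorbing condition $\e^{-2}\partial_\nu u=\partial_tu.$ The field in the matrix is thus determined without any information on the spectrum of the inclusions. By the Plancherel theorem, (\ref{stiffres}) compares the velocities in the lossless and in the absorbing wave problem, in the norm of $L^2(\ee^{-2\sigma t}dt;L^2(\Omega)).$ The comparison is uniform over forces $f$ in the matrix for which $\ee^{-\sigma t}f$ has time frequencies in $K\le|s|\le b/\e,$ and the error tends to zero as $K\to\infty.$

Below the Bragg scale the boundary term can be averaged out. Let $N$ be the Neumann Laplacian in $\Omega,$ and for a periodic arrangement set
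\[
m(k):=\frac{\la M_0(k)1,1\ra}{|Y\setminus D|}.
\]

\begin{corollary}
\label{cor:long}
For a periodic arrangement, under the assumptions of Theorem \ref{thm:res},
\[
\Bigl\|P(A_\e-k^2)^{-1}P^*-\bigl(\e^{-2}N-k^2+k\,m(k)\bigr)^{-1}\Bigr\|\le\frac{\eta(s)+C_\sigma\e s}s.
\]
\end{corollary}

\begin{proof}
Let $\widetilde T:=\e^{-2}N-k^2+km(k).$ Since $\Im m\le0,$ its form satisfies (\ref{coerc}). Take unit vectors $f,f'\in L^2(\Omega),$ and put $u=T_{M_0}^{-1}f,$ $v=(\widetilde T^*)^{-1}f'.$ By (\ref{coerc}), the functions $u,v$ are $O(1/s)$ in $H^1(\Omega),$ and their gradients are $O(\e)$ in $L^2(\Omega).$ Further,
\[
\bigl\la(\widetilde T^{-1}-T_{M_0}^{-1})f,f'\bigr\ra=k\sum_j\Bigl(\la M_0\gamma_ju,\gamma_jv\ra-m\la u,v\ra_{(Y\setminus D)+j}\Bigr).
\]
The $j$th term vanishes if both functions are constant on the $j$th cell. By the Poincar\'e inequality, the right-hand side is bounded by
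\[
C_\sigma s\bigl(\|\nabla u\|\|v\|_{H^1}+\|u\|_{H^1}\|\nabla v\|\bigr)\le C_\sigma\e.
\]
Now use (\ref{stiffres}).
\end{proof}

The spectrum of $N$ contains an interval $[0,c].$ For small $\e s$ the approximating resolvent therefore has norm of exact order $1/s,$ and the error is of smaller order when $1\ll s\ll\e^{-1}.$ In case (a), it is the resolvent of the damped wave equation
\begin{equation}
\partial_t^2u+\frac{|\Gamma|}{|Y\setminus D|}\,\partial_tu+\e^{-2}Nu=f.
\label{telegraph}
\end{equation}
In case (b), a band function $\mu(\theta)$ of $N$ gives rise to the dispersion relation
\begin{equation}
|\Gamma|\cot\varphi-\csc\varphi\int_{{\mathbb S}^{d-1}}\sqrt{\rho(\omega)\rho(-\omega)}\,d\omega=|Y\setminus D|\Bigl(k-\frac{\mu(\theta)}{\e^2k}\Bigr),
\label{KPd}
\end{equation}
which is the multi-dimensional counterpart of (\ref{KP1}).

\section{Energy transport and the main result}
\label{sec:transport}

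For fixed $\sigma,$ Theorem \ref{thm:res} describes times of order $1/\sigma.$ We now derive estimates that hold for all times. The point is that the constant $C$ in Theorem \ref{thm:cluster} below does not depend on $\sigma.$

\subsection{Observation of the matrix from the inclusions}

\begin{lemma}
\label{lem:obs}
Let $E_0\subset\Gamma$ have positive measure. For $\kappa\in[0,b]$ and $u\in H^1(\Omega),$ define $r\in H^1(\Omega)^*$ by $r[v]:=\la\nabla u,\nabla v\ra_\Omega-\kappa^2\la u,v\ra_\Omega.$ Then
\[
\|u\|^2_{H^1(\Omega)}\le C\Bigl(\sum_j\|\gamma_ju\|^2_{L^2(E_0)}+\|r\|^2\Bigr),
\]
where $C$ depends also on $E_0,$ but not on $\kappa.$
\end{lemma}

\begin{proof}
I. Let ${\mathcal U}$ be a smooth outer collar of $\Gamma$ of width less than $\delta_0/2.$ Let $\|r\|_{\mathcal U}$ be the norm of $r$ on the functions in $H^1({\mathcal U})$ that vanish on the outer boundary of ${\mathcal U}.$ We claim that for each $\delta>0$
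\begin{equation}
\|u\|^2_{L^2(\Gamma)}\le\delta\|u\|^2_{H^1({\mathcal U})}+C(\delta)\bigl(\|u\|^2_{L^2(E_0)}+\|r\|^2_{\mathcal U}\bigr).
\label{local}
\end{equation}
Suppose not. By compactness of the trace map, there are $\kappa\in[0,b]$ and a solution of $(\Delta+\kappa^2)u=0$ in ${\mathcal U}$ with $\partial_\nu u=0$ on $\Gamma,$ $u=0$ almost everywhere on $E_0,$ and $\|u\|_{L^2(\Gamma)}=1.$ This solution is smooth up to $\Gamma.$ At a density point of $E_0$ its trace vanishes to infinite order. By the boundary condition and the equation, so does $u$ itself.

Reflect $u$ evenly across $\Gamma$ in normal coordinates. The result solves an elliptic equation with real Lipschitz leading coefficients and bounded lower-order coefficients. Such equations have the strong unique continuation property \cite{AKS}, \cite[Theorem 17.2.6]{Hor}: a solution vanishing to infinite order at a point vanishes near it. Since ${\mathcal U}$ is connected, $u=0,$ which is a contradiction.

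II. Let $\widetilde u$ be the extension of $u$ by zero to $\R^d.$ For $v\in H^2(\R^d),$
\[
\la\widetilde u,(-\Delta-\kappa^2)v\ra=r[v|_\Omega]+\sum_j\la\gamma_ju,\gamma_j\partial_\nu v\ra.
\]
Hence $\|(\Delta+\kappa^2)\widetilde u\|_{H^{-2}}\le C\Sigma,$ where $\Sigma^2:=\|r\|^2+\sum_j\|\gamma_ju\|^2.$ Write $\widetilde u=u_1+u_2,$ where the Fourier transforms of $u_1$ and $u_2$ are supported in $|\xi|\le b+1$ and in its complement, respectively. Then $\|u_2\|\le C\Sigma.$

The set $\Omega_0$ occupies a fixed fraction of every ball of radius $L.$ By the Logvinenko-Sereda theorem \cite{LS, Kov}, the $L^2$ norm of a function with Fourier support in a fixed ball is bounded by a constant times its $L^2$ norm on such a set. Since $u_1=-u_2$ on $\Omega_0,$ we obtain $\|u_1\|\le C\|u_2\|.$ Together with $\|\nabla u\|^2\le b^2\|u\|^2+\|r\|\|u\|_{H^1},$ this gives $\|u\|_{H^1(\Omega)}\le C\Sigma.$

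Finally, sum (\ref{local}) over the disjoint collars of the inclusions, insert the result into $\Sigma,$ and take $\delta$ small.
\end{proof}

\subsection{Opacity}

\begin{theorem}
\label{thm:cluster}
Suppose that $|E|>0.$ There is a constant $C$ such that for every $\sigma\in(0,1]$ there exists $K$ with the following property. If $K\le s\le b/\e,$ and $u$ lies in the spectral subspace of $\sqrt{A_\e}$ for the interval $[s-\sigma,s+\sigma],$ then
\begin{equation}
\|u\|_\Omega^2+(\e s)^{-2}\|\nabla u\|_\Omega^2\le C\sigma\|u\|^2.
\label{cluster}
\end{equation}
\end{theorem}

\begin{proof}
Fix a compact set $E_0\subset E$ of positive measure, independently of $\sigma.$ Let $\|u\|=1$ and $s\ge2.$ Then $\|\sqrt Au\|\le s+1,$ and hence $\|u\|_{H^1(\Omega)}\le C.$ The function $f:=(A-k^2)u$ satisfies $\|f\|\le C\sigma s.$

In $D_j$ we have $\Pi(k)\gamma_ju=u-R_0(k)f.$ By (\ref{Dir}),
\[
\sum_j\Bigl(\|\Pi(k)\gamma_ju\|^2+|k|^{-2}\|\nabla\Pi(k)\gamma_ju\|^2\Bigr)\le C,
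\]
with $C$ independent of $\sigma.$ Now (\ref{diss}), (\ref{absorb}) and (\ref{trace}) give
\begin{equation}
\sum_j\|\gamma_ju\|^2_{L^2(E_0)}\le C\sigma+\eta(s).
\label{smalltrace}
\end{equation}

Next, let $r$ be as in Lemma \ref{lem:obs} with $\kappa=\e s.$ Since $T_M(k)(u|_\Omega)=S(-\overline k)^*f,$
\[
\e^{-2}r[v]=\la f,S(-\overline k)v\ra+(k^2-s^2)\la u,v\ra_\Omega-k\sum_j\la M(k)\gamma_ju,\gamma_jv\ra.
\]
By Lemma \ref{lem:apriori}, $\|r\|\le C_\sigma\e^2s\le C_\sigma/s.$ Lemma \ref{lem:obs} and (\ref{smalltrace}) now yield $\|u\|^2_\Omega\le C\sigma+\eta(s).$ Finally,
\[
(\e s)^{-2}\|\nabla u\|_\Omega^2=\|u\|_\Omega^2+(\e s)^{-2}r[u]\le\|u\|_\Omega^2+C_\sigma/s.
\]
It remains to choose $K$ large.
\end{proof}

\begin{remark}
{\rm For a periodic arrangement, (\ref{cluster}) passes to almost every fibre of the Gelfand transform. By continuity of Riesz projections in the quasimomentum, it then holds for every Bloch wave with frequency in $[K,b/\e].$ So \emph{all} such Bloch waves have vanishing weight in the matrix as $K\to\infty.$}
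\end{remark}

We say that a solution of $\partial_t^2U+AU=0$ has \emph{frequencies in} an interval if
\[
U(t)=\ee^{-\ii t\sqrt A}U_++\ee^{\ii t\sqrt A}U_-,
\]
with $U_\pm$ in the spectral subspace of $\sqrt A$ for that interval. Its energy density is $e(t):=|\partial_tU|^2+a|\nabla U|^2.$ We write $\En$ for the conserved total energy and $\En_\Omega(t)$ for the energy in the matrix. We measure transport in the original variable $x=\e y$ by
\[
{\mathcal D}(t):=\sup_X\frac1\En\int X(\e y)\bigl(e(t,y)-e(0,y)\bigr)\,dy,
\]
where $X$ runs over bounded real functions with $|\nabla X|\le1.$ This is the Kantorovich distance between the normalised energy distributions at times $0$ and $t.$ Integration by parts gives
\begin{equation}
\frac d{dt}\int X(\e y)\,e\,dy=-2\e\,\Re\int a\,(\nabla X)(\e y)\cdot\nabla U\,\overline{\partial_tU}\,dy,
\label{flux}
\end{equation}
and the right-hand side is bounded in modulus by $\En_\Omega(t)+\e\En.$ In particular, ${\mathcal D}(t)\le C|t|$ for every solution.

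\begin{definition}
The composite is \emph{opaque} if for each $b>0$ there is a constant $C$ with the following property. For every $\sigma\in(0,1]$ there exists $K$ such that, for all $\e\in(0,1],$ every solution with frequencies in $[K,b/\e]$ satisfies
\[
{\mathcal D}(t)\le C(1+\sigma|t|)\qquad\text{for all }t\in\R.
\]
\end{definition}

\begin{theorem}
\label{thm:opaque}
If $|E|>0,$ then the composite is opaque, for any arrangement of the inclusions as in Section \ref{sec:op}. Moreover, with the same quantifiers,
\begin{equation}
\int_{t_0}^{t_0+1/\sigma}\En_\Omega(t)\,dt\le C\En\qquad\text{for all }t_0\in\R.
\label{dwell}
\end{equation}
\end{theorem}

\begin{proof}
We have $\En=2\|\sqrt AU_+\|^2+2\|\sqrt AU_-\|^2,$ so it suffices to prove (\ref{dwell}) when $U_-=0.$ Split $U=\sum_nU_n$ according to the intervals $I_n=[K+n\sigma,K+(n+1)\sigma),$ $n\ge0.$ Let $\En_n$ be the energy of $U_n,$ so that $\sum_n\En_n=\En,$ and set $V_n:=(\partial_tU_n,\e^{-1}\nabla U_n)|_\Omega.$ By (\ref{cluster}), $\|V_n(t)\|^2\le C\sigma\En_n$ for all $t.$

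Take a Schwartz function $\psi$ with $|\psi|\ge1$ on $[0,1]$ and Fourier support in $[-1,1].$ The time spectrum of $\psi(\sigma(t-t_0))V_n(t)$ lies within distance $\sigma$ of $-I_n,$ so at most four of these spectra overlap at any point. By the Plancherel theorem,
\[
\int_{t_0}^{t_0+1/\sigma}\En_\Omega\,dt\le4\sum_n\int_\R\bigl|\psi(\sigma(t-t_0))\bigr|^2\|V_n(t)\|^2dt\le C\sum_n\En_n.
\]
This proves (\ref{dwell}). By (\ref{flux}), it follows that ${\mathcal D}(t)\le C(1+\sigma|t|)+\e|t|.$ Enlarging $K,$ we may assume that $\e\le b/K\le\sigma.$
\end{proof}

\subsection{Ballistic transport in the Kronig-Penney case}

\begin{theorem}
\label{thm:transp}
Let $D$ be positively curved and of constant width, and let the arrangement be periodic. For each $b>0$ there is $c>0$ such that for all $K,T\ge1$ one can find $\e$ and a solution with frequencies in $[K,b/\e]$ for which ${\mathcal D}(T)\ge cT.$ In particular, the composite is not opaque.
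\end{theorem}

\begin{proof}
I. \emph{A Bloch wave of the effective model.} Let $\mu(\theta,\tau)$ be the lowest eigenvalue of the form
\[
\|\nabla\psi\|^2_{Y\setminus D}-\tau\la W\psi|_\Gamma,\psi|_\Gamma\ra
\]
on $\theta$-quasiperiodic functions in $\Omega,$ and let $\psi_{\theta,\tau}$ be the eigenfunction normalised in $L^2(Y\setminus D).$ Since $\Omega$ is connected, $\mu(0,0)=0$ is simple, and $\mu(\theta,0)>0$ for small $\theta\ne0.$ We can therefore fix $\theta$ such that $\mu_0:=\mu(\theta,0)$ is simple, $0<\mu_0<b^2,$ and $\nabla_\theta\mu(\theta,0)\neq0.$ This gradient equals $2\Im\int_{Y\setminus D}\nabla\psi_{\theta,0}\,\overline{\psi_{\theta,0}}.$ If ${\bf n}$ is the unit vector in its direction, then for small $\tau$
\[
\Im\int_{Y\setminus D}{\bf n}\cdot\nabla\psi_{\theta,\tau}\,\overline{\psi_{\theta,\tau}}\ge2c_0>0.
\]

Take $s$ large with $s\ell-\pi(d-1)/2\in\pi/2+2\pi{\mathbb Z}.$ By (\ref{MKP}),
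\begin{equation}
\|M_{\rm KP}(s+\ii\sigma)+W\|\le C\sigma.
\label{nearW}
\end{equation}
By continuity, the equation $\tau s=\mu(\theta,\tau)$ has a solution $\tau\in(0,2\mu_0/s).$ Put $\e:=\sqrt{\tau/s},$ so that $\e s\to\sqrt{\mu_0}$ as $s\to\infty.$ Then $t_{-W}(s)[\psi_{\theta,\tau},v]=0$ for all compactly supported $v.$

Multiply $\psi_{\theta,\tau}$ by a real cut-off function $\chi(y/R)$ and normalise. For fixed $s$ and $\e,$ the commutators with the cut-off tend to zero as $R\to\infty.$ We thus obtain $u\in H^1(\Omega)$ with
\[
\|u\|_\Omega=1,\qquad\|u\|_{H^1(\Omega)}\le C,\qquad\|T_{-W}(s)u\|_{H^1(\Omega)^*}\le1,\qquad\Im\int_\Omega{\bf n}\cdot\nabla u\,\overline u\ge c_0.
\]

II. \emph{A quasimode of $A$.} Let $\sigma$ be small, $k=s+\ii\sigma,$ and let $s$ be large depending on $\sigma.$ Proposition \ref{prop:cw}, (\ref{nearW}) and the self-adjointness of $W$ give
\[
\|T_M(k)u\|_{H^1(\Omega)^*}\le C\sigma s,\qquad-\Im\sum_j\la M(k)\gamma_ju,\gamma_ju\ra\le C\sigma.
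\]
Put $v:=S(k)u.$ By the second inequality and (\ref{diss}), $\|v\|\le C$ and $\|\sqrt Av\|\le Cs.$ For all $V\in H^1(\R^d)$ we have $\|V\|_{H^1(\Omega)}\le Cs^{-1}\|(A+s^2)^{1/2}V\|.$ So the first inequality and (\ref{lift}) imply that
\[
\bigl\|(A-k^2)(A+s^2)^{-1/2}v\bigr\|\le C\sigma.
\]
Since $|\lambda^2-k^2|\ge|\lambda-s|(\lambda^2+s^2)^{1/2}$ for $\lambda\ge0,$ it follows that $\|(\sqrt A-s)v\|\le C\sigma.$

III. \emph{The energy flux.} Let $v_1$ be the spectral projection of $v$ for $\sqrt A$ and the interval $[s-\sqrt\sigma,s+\sqrt\sigma].$ For large $s$ this interval lies in $[K,b/\e].$ Set $U(t):=\ee^{-\ii t\sqrt A}v_1.$ Then $\En\le Cs^2.$ By the spectral theorem, for $0\le t\le T$ the pair $(U,\partial_tU)$ differs from $\ee^{-\ii st}(v,-\ii sv)$ by at most $Cs\sqrt\sigma\,T$ in the energy norm.

The flux
\[
J(U,\partial_tU):=-2\e\,\Re\int a\,{\bf n}\cdot\nabla U\,\overline{\partial_tU}
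\]
is a quadratic form bounded by the energy. For large $s,$
\[
J(v,-\ii sv)=2\e s\,\Im\int a\,{\bf n}\cdot\nabla v\,\overline v\ge\frac{2c_0s}\e-C\e s^2\ge\frac{c_0}b\,s^2.
\]
If $\sigma$ is small enough, depending on $T,$ then $J(U,\partial_tU)\ge c_0s^2/(2b)$ on $[0,T].$ Integrate (\ref{flux}) with $X(x)=\max\{-n,\min\{n,{\bf n}\cdot x\}\}$ and let $n\to\infty.$ This gives ${\mathcal D}(T)\ge cT.$
\end{proof}

\subsection{The main result}

\begin{theorem}
\label{thm:main}
Let $d\ge2,$ let $D$ be positively curved with real-analytic boundary, and let the arrangement be periodic. The following statements are equivalent:

{\rm (i)} $D$ does not have constant width;

{\rm (ii)} for each $\sigma\in(0,1]$ one has $\|M(s+\ii\sigma)+\ii\|_*\to0$ as $s\to+\infty;$

{\rm (iii)} the composite is opaque.

\noindent If they hold, the norm-resolvent asymptotics (\ref{mainres}) is given by the absorbing problem (\ref{imped}). If they fail, it is given by the Kronig-Penney model (\ref{MKP}). These asymptotics, and the implication from {\rm (i)} to {\rm (iii)}, hold for all the arrangements of Section \ref{sec:op}.
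\end{theorem}

\begin{proof}
If (i) holds, then $|\Gamma\setminus E|=0$ by Proposition \ref{prop:rigid}. Statements (ii) and (iii) follow from Proposition \ref{prop:escape} and Theorem \ref{thm:opaque}.

If $D$ has constant width, then (iii) fails by Theorem \ref{thm:transp}. Further, the function $g:=1+W1$ is non-zero and satisfies $Wg=g.$ Hence
\[
(M_{\rm KP}+\ii)g=2\ii\zeta(1+\zeta)^{-1}g,\qquad|\zeta|=\ee^{-\sigma\ell},
\]
and (ii) fails by Proposition \ref{prop:cw}. The resolvent asymptotics are those of Theorem \ref{thm:res}.
\end{proof}

\section{Relation to earlier results}
\label{sec:earlier}

1. The reduction of a high-contrast problem to Dirichlet-to-Neumann maps comes from \cite{Fr, CK, CEK}. The estimates of \cite{CC, CEK, CKS} concern frequencies of order one, where the periodic composite is described by Zhikov's function
\[
\beta(k^2)=|Y\setminus D|k^2-\la\Lambda(k)1,1\ra.
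\]
Our results describe the range above this one. In particular, in case (a) of Theorem \ref{thm:res} they give $\beta(k^2)=|Y\setminus D|k^2+\ii|\Gamma|k+o(k)$ on each line $\Im k=\sigma.$ Higher frequencies in stiff problems on bounded domains have been studied through eigenvalue estimates and, for ordinary differential operators, WKB expansions \cite{LNP, BG}. The theory of Fabry-P\'erot resonances in \cite{ALLSU} treats a fixed resonance as the contrast grows. We are not aware of an earlier effective law for (\ref{orig}), $d\ge2,$ that is uniform for $1\ll k\lesssim\e^{-1},$ or of an earlier bound on transport for all times in this range.

\medskip

\noindent 2. Both effective models can be read as quantum graphs attached to the matrix. The operator $-kM_{\rm KP}$ is the $M$-matrix of a soft edge of length $\ell,$ as in \cite{CK}, with one edge for each normal chord. The ratio of curvatures in $W$ and the phase shift $\pi(d-1)/2$ play the part of the Datta -- Das Sarma weights used there. In the absorbing case $-kM_0=\ii k$ is the Weyl function of a half-line, so the edges are infinite. The Kronig-Penney model of \cite{CK} therefore survives in higher dimensions, but within the class of Theorem \ref{thm:main} it does so only for inclusions of constant width.

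\medskip

\noindent 3. Lemma \ref{lem:escape} is a boundary version, in the frequency domain, of the Kuznecov sum formula \cite{Zel}. Its wave front argument is the one used for boundary traces in \cite{HHHZ}. The role of normally returning geodesics, and of the assumption that they have measure zero, is known for period integrals on closed manifolds \cite{CGT, WX}, and is modelled on the theory of two-term spectral asymptotics \cite{SV}. Normal periodic orbits of planar billiards and their relation to constant width are considered in \cite{SDC}. What we add is the uniform link between this geometry and the resolvent of the composite, and the passage from it to estimates for all times.

\medskip

\noindent 4. It is a familiar idea that a dense family of undamped oscillators acts as a source of damping, both in structural acoustics \cite{PSR} and in the theory of conservative extensions of dissipative media \cite{FS}. The condition in (\ref{imped}) has the form of the Leontovich condition, which is usually derived for lossy bodies. Here it holds without losses, and Theorem \ref{thm:main} identifies the analytic, positively curved shapes for which it fails. For $d=2$ the results apply to $H$-polarised electromagnetic waves in arrays of dielectric rods of permittivity $\e^{-2}.$

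\medskip

\noindent 5. Our estimates give no rate for $\eta(s),$ or for $K$ in terms of $\sigma.$ Some upper restriction on the frequency is necessary in Theorem \ref{thm:cluster}. A periodic arrangement leaves a slab free of inclusions, and a plane wave cut off to this slab gives a function $v$ supported in $\Omega$ with $\|(\sqrt A-s)v\|\le C(\e^2s)^{-1}\|v\|.$ Thus (\ref{cluster}) fails for $s\gg\e^{-2}.$ We do not know where the threshold between $\e^{-1}$ and $\e^{-2}$ lies, nor whether every $C^\infty$ positively curved domain of non-constant width has $|E|>0.$

\begin{thebibliography}{99}

\bibitem{ALLSU} H. Ammari, B. Li, P. Liu, Y. Shao, A. Uhlmann. Frequency-dependent capacitance matrix formulation for Fabry-P\'erot resonances in two and three dimensional systems. arXiv:2605.27572.

\bibitem{AKS} N. Aronszajn, A. Krzywicki, J. Szarski. A unique continuation theorem for exterior differential forms on Riemannian manifolds. {\it Ark. Mat.} {\bf 4} (1962).

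\bibitem{BG} N. Babych, Yu. Golovaty. Complete WKB asymptotics of high frequency vibrations in a stiff problem. arXiv:0810.0238.

\bibitem{BS} M. Sh. Birman, T. A. Suslina. Second order periodic differential operators. Threshold properties and homogenization. {\it St. Petersburg Math. J.} {\bf 15} (2004).

\bibitem{CGT} Y. Canzani, J. Galkowski, J. A. Toth. Averages of eigenfunctions over hypersurfaces. arXiv:1705.09595.

\bibitem{CC} K. D. Cherednichenko, S. Cooper. Resolvent estimates for high-contrast elliptic problems with periodic coefficients. {\it Arch. Ration. Mech. Anal.} {\bf 219} (2016); arXiv:1404.5342.

\bibitem{CEK} K. D. Cherednichenko, Yu. Yu. Ershova, A. V. Kiselev. Effective behaviour of critical-contrast PDEs: micro-resonances, frequency conversion, and time dispersive properties. I. {\it Comm. Math. Phys.} {\bf 375} (2020); arXiv:1808.03961.

\bibitem{CK} K. D. Cherednichenko, A. V. Kiselev. Norm-resolvent convergence of one-dimensional high-contrast periodic problems to a Kronig-Penney dipole-type model. {\it Comm. Math. Phys.} {\bf 349} (2017); arXiv:1510.03364.

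\bibitem{CKS} S. Cooper, I. Kamotski, V. P. Smyshlyaev. Quantitative multiscale operator-type approximations for asymptotically degenerating spectral problems. arXiv:2307.13151.

\bibitem{FS} A. Figotin, J. H. Schenker. Spectral theory of time dispersive and dissipative systems. {\it J. Stat. Phys.} {\bf 118} (2005).

\bibitem{Fr} L. Friedlander. On the density of states of periodic media in the large coupling limit. {\it Comm. Partial Differential Equations} {\bf 27} (2002).

\bibitem{Halpern} B. Halpern. Strange billiard tables. {\it Trans. Amer. Math. Soc.} {\bf 232} (1977).

\bibitem{HHHZ} X. Han, A. Hassell, H. Hezari, S. Zelditch. Completeness of boundary traces of eigenfunctions. arXiv:1311.0935.

\bibitem{HL} R. Hempel, K. Lienau. Spectral properties of periodic media in the large coupling limit. {\it Comm. Partial Differential Equations} {\bf 25} (2000).

\bibitem{Hor} L. H\"ormander. {\it The Analysis of Linear Partial Differential Operators III.} Springer, 1985.

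\bibitem{Kov} O. Kovrijkine. Some results related to the Logvinenko-Sereda theorem. {\it Proc. Amer. Math. Soc.} {\bf 129} (2001).

\bibitem{LNP} M. Lobo, S. A. Nazarov, E. P\'erez. Asymptotically sharp uniform estimates in a scalar spectral stiff problem. {\it C. R. M\'ecanique} {\bf 331} (2003), 325--330.

\bibitem{LS} V. N. Logvinenko, Yu. F. Sereda. Equivalent norms in spaces of entire functions of exponential type. {\it Teor. Funkts. Funktsional. Anal. i Prilozhen.} {\bf 20} (1974).

\bibitem{MS} R. B. Melrose, J. Sj\"ostrand. Singularities of boundary value problems. I, II. {\it Comm. Pure Appl. Math.} {\bf 31} (1978), {\bf 35} (1982).

\bibitem{PSR} A. D. Pierce, V. W. Sparrow, D. A. Russell. Fundamental structural-acoustic idealizations for structures with fuzzy internals. {\it J. Vib. Acoust.} {\bf 117} (1995).

\bibitem{SV} Yu. Safarov, D. Vassiliev. {\it The Asymptotic Distribution of Eigenvalues of Partial Differential Operators.} Amer. Math. Soc., 1997.

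\bibitem{SDC} C. Salazar, J. G. Damasceno, M. J. D. Carneiro. Bifurcations in the family of billiards associated with the curvature flow. arXiv:2410.02509.

\bibitem{WX} E. L. Wyman, Y. Xi. A two term Kuznecov sum formula. arXiv:2204.13525.

\bibitem{Zel} S. Zelditch. Kuznecov sum formulae and Szeg\H o limit formulae on manifolds. {\it Comm. Partial Differential Equations} {\bf 17} (1992).

\bibitem{Zh1} V. V. Zhikov. On an extension of the method of two-scale convergence and its applications. {\it Sb. Math.} {\bf 191} (2000).

\bibitem{Zh2} V. V. Zhikov. On spectrum gaps of some divergent elliptic operators with periodic coefficients. {\it St. Petersburg Math. J.} {\bf 16} (2005).

\end{thebibliography}

\end{document}
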